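# Kernel Methods Attain the Computational Limit in Nonlinear Factor Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nonlinear factor models promise to extract more from a large panel than principal components do, but it has not been known how much of this gain a feasible method can collect. We consider $N$ series at $T$ dates, each an unknown $\alpha$-smooth function of $r$ latent factors plus noise, with no pervasiveness or identification condition. For $\alpha\ge r/2$, a layered form of kernel PCA estimates the common component in polynomial time with squared error
$$N^{-1}+\min\{T,\ \sqrt{NT},\ NT^{1/4}\}^{-2\alpha/(2\alpha+r)},$$
up to a subpolynomial factor. No low-degree polynomial does better. Linear methods can at best replace the minimum by $\min\{N,T\}$, while unlimited computation replaces it by $T$. When $T\le N^2$ we determine the rate for every $\alpha$ and, under a planted clique conjecture, show that it is optimal among all polynomial-time algorithms, both for estimation and for diffusion index forecasting.

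## 1 Introduction

Factor models summarize many series by a few latent variables. In macroeconomics they underlie diffusion index forecasting, where the principal components of a panel serve as predictors (Stock and Watson, 2002; Bai and Ng, 2002). The series need not depend linearly on the factors, however, and several authors have sought to exploit this (Yalcin and Amemiya, 2001; Bai and Ng, 2008).

Kutateladze (2021) extracts factors by kernel PCA (kPCA) and reports forecasting gains over linear PCA. The theory there gives consistency, either under a linear factor structure in a finite-dimensional feature space or for independent observations. It does not say whether kernel methods can converge faster than linear ones, or whether another feasible method could be faster still.

We study these questions in a model that is large, static and nonparametric. Write $\nu=2\alpha/(2\alpha+r)$. Existing guarantees are of three kinds.

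- Truncated singular value decomposition needs no identification condition and reaches $\min\{N,T\}^{-\nu}$, by the argument of Xu (2018).
- Global least squares reaches $N^{-1}+T^{-\nu}$ up to logarithms, but involves a nonconvex search. See Gao, Lu and Zhou (2015) for networks and Shen and Xiu for autoencoders.
- Local PCA (Feng, 2023) is feasible and can attain the nonparametric regression rate. It requires that distances between observations be informative about distances between factors.

The closest computational results concern networks (Luo and Gao, 2024) and clustering. For $T$ points from $K$ separated Gaussian clusters in $\mathbb R^N$, Even, Giraud and Verzelen (2025) found a low-degree barrier at squared separation $\min\{\sqrt N,K\sqrt{N/T}\}$. Carpentier and Verzelen (2026a) found a second barrier at $K/T^{1/4}$, which they matched for random orthogonal centers in dimension $K$. Our lower bound uses their prior, with a different proof. Our algorithm builds on the iterated tensor projections of Liu and Li (2022) and Diakonikolas and Kane (2025), whose sample requirements are large polynomials.

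This study determines the rate available to feasible methods. The main difficulty is the upper bound. The common components form a continuum of arbitrary geometry, so there are no separated clusters to find, and every exponent must be sharp.

Section 2 gives the model, the estimator and the main theorems. Section 3 treats forecasting and Section 4 concludes. Proofs are in the Appendix.

**Notation.** The norm $\|\cdot\|$ is Euclidean or spectral, and $\|\cdot\|_F$ is the Frobenius norm. The matrix $eig_d(M)$ holds the $d$ leading eigenvectors of $M$, or all of them if there are fewer. Throughout, $N$ is large and $N^{1/B}\le T\le N^B$ for a fixed $B$. Put
$$L=\log(NT),\qquad \omega=e^{\sqrt{L\log L}}=(NT)^{o(1)},\qquad \ell=\big\lceil\sqrt{L/\log L}\,\big\rceil .$$
Then $(NT)^{1/\ell}\le\omega$, $L^\ell\le L\omega$ and $C^\ell=\omega^{o(1)}$. The abbreviation w.h.p. means with probability at least $1-(NT)^{-a}$ for any prescribed $a$. Constants $c,C$ depend only on $\alpha,r,B,a$ and the sub-Gaussian bound below. Running time counts real arithmetic operations, random draws and eigendecompositions.

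## 2 Methodology

### 2.1 Nonlinear Factor Models

We observe the $T\times N$ matrix $X$ with rows
$$X_t=\theta_t+e_t,\qquad \theta_t=g(F_t)\in\mathbb R^N,\qquad F_t\in[0,1]^r. \tag{1}$$
Both $g=(g_1,\dots,g_N)$ and the factors are unknown. The matrix $\Theta$ has rows $\theta_t$.

**Assumption A.**

(a) The derivatives of each $g_i$ of orders $0,\dots,\lceil\alpha\rceil-1$ are bounded by one. Those of the highest order are Hölder with exponent $\alpha-\lceil\alpha\rceil+1$ and constant one.

(b) Every axis-parallel cube $Q\subset[0,1]^r$, of volume $|Q|$, contains at least $\lfloor T|Q|/\omega\rfloor$ of the points $F_t$.

(c) The $e_{it}$ are independent, with mean zero, variance one and sub-Gaussian norm below a fixed bound that admits $N(0,1)$.

The factor path is treated as fixed, so its dynamics are restricted only by (b). That condition holds w.h.p. for a stationary, geometrically $\beta$-mixing process with density bounded below, by coupling every $\lceil L^2\rceil$-th date with an independent sample. The error laws may be unknown and may differ across entries. Known variances below one reduce to (c) by adding Gaussian noise. The map $g$ may fold, intersect itself, or have factors of any strength.

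The *risk* of an estimator is the supremum of $(NT)^{-1}\mathbb E\|\hat\Theta-\Theta\|_F^2$ under Assumption A. With $\kappa=r/(2\alpha)$, so that $\nu=1/(1+\kappa)$, define
$$\rho=N^{-1}+T^{-\nu}+\min\big\{N^{-1/2},\ (NT)^{-\nu/2}+(NT^{1/4})^{-\nu}\big\}. \tag{2}$$
For $\alpha\ge r/2$, this has the order displayed in the abstract.

### 2.2 Layered Kernel Method

The basic task is to find a direction correlated with a rare signal. Suppose each date has $\ell$ *views*
$$x_t^b=u_t^b+\tau\varepsilon_t^b,\qquad \|u_t^b\|\le1,\qquad b=1,\dots,\ell .$$
Each view has dimension at most $N$, the $u_t^b$ are nonrandom, and the entries of the $\varepsilon_t^b$ satisfy A(c). The dates form disjoint folds $I_0,\dots,I_\ell$, each of size at most $T$. Fix a constant $c_0\in(0,1)$.

**Algorithm 1 (layered kPCA with rank $d$).**

1. *Linear layer.* For each $b$, order the eigenvectors of $T^{-1}\sum_{t\in I_1}(x_t^bx_t^{b\top}-\tau^2I)$ by decreasing eigenvalue. Let $P_b$ project on the first $d_0=\min\{d,\lfloor\tau^{-2}\rfloor\}$. Let $W_b$ hold those of ranks $d_0+1,\dots,d$, and put $V_1=W_1$. If some $W_b$ is empty, skip steps 2 and 3.

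2. *Kernel layers.* For $j=2,\dots,\ell$, put $V=V_{j-1}\otimes W_j$ and
$$\hat M=\frac1T\sum_{t\in I_j}V^\top\bigotimes_{b\le j}\big(x_t^bx_t^{b\top}-\tau^2I\big)\,V. \tag{3}$$
Set $U_j=eig_d(\hat M)$ and $V_j=VU_j$.

3. *Pre-images.* For $t\in I_0$ and $j\le\ell$, define the positive semidefinite matrix $A_{tj}$ by
$$\operatorname{tr}(A_{tj}Y)=\operatorname{tr}V_\ell^\top\Big(\bigotimes_{b<j}x_t^bx_t^{b\top}\otimes Y\otimes I\otimes\dots\otimes I\Big)V_\ell .$$

4. *Output.* For $t\in I_0$ and $j\le\ell$, form $P_jx_t^j$, $A_{tj}x_t^j$, and the average of the $x_s^1$ over those $s\in I_0\setminus\{t\}$ with $\langle x_s^1,x_t^1\rangle\ge c_0^2/2$. Return the nonzero vectors, normalized.

Layer $j$ is noise-corrected kPCA for the product of the preceding layer's kernel and a linear kernel. The large tensors are never stored, because $Z_j=V_j^\top(Y_1\otimes\dots\otimes Y_j)V_j$ obeys
$$Z_j=U_j^\top\big(Z_{j-1}\otimes W_j^\top Y_jW_j\big)U_j .$$
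The running time is therefore polynomial in $N$, $T$ and $d$.

**Proposition 2.1.** Let $c_0\le\|u_*^b\|\le1$ for all $b$. Call $t$ *good* if $\|u_t^b-u_*^b\|\le1/\omega$ for all $b$. Suppose each fold has at least $wT$ good dates, and let $d=\lceil\omega/w\rceil$. Suppose also that $N^{-1/2}\le\tau\le1/\omega$, that $T\ge\omega^4dN\tau^2$, and that either
$$\text{(i) } T\ge\omega^4\big(d^2N\tau^4+d^4\tau^8\big)\qquad\text{or}\qquad\text{(ii) } N\tau^4\le\omega^{-4}.$$
Then w.h.p. some output $a$, belonging to some view $b$, satisfies $\langle a,u_*^b\rangle\ge1/\omega$.

*Proof.* See Appendix A.2.

The signals at the other dates are arbitrary points of the unit ball. This is what removes the need for separation or identification.

### 2.3 Nonlinear Modeling by Boosted kPCA

We apply Algorithm 1 repeatedly to the current estimation errors. By smoothness, these errors are nearly constant over small regions of factor space once a local interpolant is subtracted. The factors are unobserved, so the algorithm enumerates the interpolation nodes and guesses the coefficients.

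Let $q=\binom{\lceil\alpha\rceil-1+r}{r}$ and $\epsilon=\omega^A\rho$. The constants $A,C_1,C_2,C_3$ are fixed in Appendix A.3. Put $c_0=1/(18C_2)$ and $w=\omega^{-C_3}\epsilon^\kappa$.

**Algorithm 2.** Assign each date independently and uniformly to one of two halves, one of $\lceil\omega^5\rceil$ stages, and one of $\ell+1$ folds. Dates in the first half are *targets* and the others are used for training. Start from $\hat\theta_s=0$ for all targets and $R^2=N$. While $R^2\ge N\epsilon$, carry out the following with the training folds of the next stage.

1. Assign the series afresh, independently and uniformly, to blocks $B_0,\dots,B_\ell$.

2. For each $q$-tuple $\mathbf s$ of targets, let
$$\mathcal V_{\mathbf s}=\Big\{\sum_jc_j\hat\theta_{s_j}:\ c_j\in N^{-1}\mathbb Z,\ |c_j|\le C_1\Big\},\qquad \mathcal V=\bigcup_{\mathbf s}\mathcal V_{\mathbf s}.$$
For each training date, let $\tilde\theta_t$ minimize $\|(X_t-v)_{B_0}\|$ over $v\in\mathcal V$.

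3. For each $\mathbf s$ and each training date, draw $v_t$ uniformly from a maximal $R/\omega^2$-separated subset of $\{v\in\mathcal V_{\mathbf s}:\|v-\tilde\theta_t\|\le2C_2R\}$. Discard $t$ if this set is empty. Run Algorithm 1 with $d=\lceil\omega/w\rceil$ on
$$x_t^b=\tau(X_t-v_t)_{B_b},\qquad \tau=\sqrt{\ell+1}/(6C_2R).$$
Pool the outputs over $\mathbf s$, padding them with zeros to length $N$.

4. The candidates for a target $s$ are $\hat\theta_s$ and the vectors $\hat\theta_s+R\omega^{-2}a$ clipped to $[-1,1]^N$, where $a$ ranges over the outputs. Replace $\hat\theta_s$ by the candidate nearest to $X_s$. Then multiply $R^2$ by $1-\omega^{-4}/2$.

Finally, repeat the procedure with the halves exchanged.

### 2.4 Theory

**Theorem 2.1.** Under Assumption A, for every $\alpha>0$ and $r\ge1$, Algorithm 2 runs in time $(NT)^C$ and w.h.p.
$$\max_{t\le T}N^{-1}\|\hat\theta_t-\theta_t\|^2\le\omega^C\rho .$$
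In particular, its risk is at most $\omega^C\rho$.

*Proof.* See Appendix A.3.

Two benchmarks put this rate in context. Part (a) below is standard.

**Proposition 2.2.**

(a) The minimax risk lies between $c(N^{-1}+T^{-\nu})$ and $C(LN^{-1}+T^{-\nu})$.

(b) Every estimator $X\hat B$, where the $N\times N$ matrix $\hat B$ is any function of the data, has risk at least $c\min\{N,T\}^{-\nu}$.

*Proof.* See Appendix A.4.

Part (b) covers PCA with any number of components and any shrinkage. Algorithm 2 therefore beats all such methods by a power of $N$ whenever $T\ge N^{1+\eta}$ for a fixed $\eta>0$.

We next show that the remaining distance to the minimax risk is computational. One of the two statements uses the $k$-partite bipartite planted clique conjecture of Brennan and Bresler (2020).

**Conjecture BPC.** Consider an $N\times T_1$ matrix of independent fair bits, with $N$ and $T_1$ polynomially related and the columns divided into $k_2$ known groups of equal size. Under the alternative, choose $k_1$ rows uniformly and one column uniformly from each group, and set all entries in their intersection to one. Along any sequence with $k_1=o(\sqrt N)$ and $k_2=o(\sqrt{T_1})$, no randomized polynomial-time test has both error probabilities tending to zero.

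**Theorem 2.2.**

(a) Let $\alpha\ge r/2$ or $T\le N^2$. Every estimator whose entries are polynomials in $X$ of degree at most $\sqrt\omega$ has risk at least $\omega^{-C}\rho$.

(b) Let $\alpha\ge r$ or $T\le N^2$. Under Conjecture BPC, no randomized polynomial-time estimator has risk at most $L^{-C}\rho$ along a sequence with $N\to\infty$.

*Proof.* See Appendices A.5 and A.6.

Three remarks help to read these results. First, Theorem 2.2(a) is unconditional and permits degrees above every power of $\log N$. As a statement about all efficient algorithms it is evidence only, which is why we also give (b).

Second, each term of the rate has a source in Proposition 2.1. At squared error $\epsilon$ we have $d\approx\epsilon^{-\kappa}$ and $\tau^2\approx1/(N\epsilon)$. The condition $T\gtrsim dN\tau^2$ is statistical and gives $T^{-\nu}$. The condition $T\gtrsim d^2N\tau^4$ comes from the linear layer and gives $(NT)^{-\nu/2}$. The condition $T\gtrsim d^4\tau^8$ comes from the quadratic layer and gives $(NT^{1/4})^{-\nu}$. Deeper layers impose no new condition.

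Third, Theorem 2.2 applies to any efficiently trained autoencoder. Under the conjecture, such an estimator cannot uniformly attain the least squares rate in the range where (b) shows a gap.

## 3 Forecast Evaluation

### 3.1 Forecasting Model

Consider the nonlinear diffusion index equation
$$\mathbb E\big[Y_{t+1}\mid(F_s,X_s,Y_s)_{s\le t}\big]=m(F_t),\qquad |Y_{t+1}|\le1 .$$

**Assumption B.** The factors are random and (1) holds for $t\le2T$. Condition A(a) holds for $g$ and $m$, and A(c) holds given the factor path. Condition A(b) holds for $F_1,\dots,F_T$ with probability at least $1-1/N$. For all $f,f'$,
$$|m(f)-m(f')|\le N^{-1/2}\|g(f)-g(f')\|. \tag{4}$$

Condition (4) says that the panel reveals what matters for the target. It does not require the factors themselves to be identified.

A forecast $\hat Y_{t+1}$ may use $(X_s,Y_s)_{s\le t}$. Its *excess risk* is the supremum, under Assumption B, of
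$$T^{-1}\sum_{t=T+1}^{2T}\mathbb E\big(\hat Y_{t+1}-m(F_t)\big)^2 .$$
This is the additional mean squared prediction error relative to an oracle who observes $F_t$ and knows $m$.

### 3.2 Results

**Theorem 3.1.** There is a polynomial-time forecast with excess risk at most $\omega^C\rho$. If $\alpha\ge r$ or $T\le N^2$, then under Conjecture BPC no polynomial-time forecast has excess risk at most $L^{-C}\rho$ along a sequence with $N\to\infty$.

*Proof.* See Appendix A.7.

Table 1 illustrates the estimation rates. By Theorem 3.1, the middle row is also attained in forecasting.

**Table 1.** Exponent $\gamma$ of the risk $N^{-\gamma+o(1)}$ for $\alpha=2$ and $r=4$.

| | $T=N$ | $N^{3/2}$ | $N^2$ | $N^3$ | $N^4$ |
|---|---|---|---|---|---|
| Linear methods | 1/2 | 1/2 | 1/2 | 1/2 | 1/2 |
| Algorithm 2 and the low-degree limit | 1/2 | 5/8 | 3/4 | 7/8 | 1 |
| Unlimited computation | 1/2 | 3/4 | 1 | 1 | 1 |

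## 4 Concluding Remarks

Linear methods gain nothing in rate from a sample longer than the cross-section. Layered kernel methods do gain, and over the ranges of Theorem 2.2 they collect all that the stated computational benchmarks allow.

Several questions remain. When $\alpha<r/2$ and $T>N^2$, we do not claim that (2) is optimal. The results of Carpentier and Verzelen (2026b) suggest that moments of higher order create further regimes there. Dependent errors and unknown error variances are not covered. Finally, Algorithm 2 uses $\alpha$ and $r$, its running time has an exponent that grows with $q$, and the factor $\omega^C$ is large. We make no claim about its performance at macroeconomic sample sizes.

## Appendix

### A.1 Two lemmas

**Lemma A.1.** Let $\psi=y^1\otimes\dots\otimes y^j$, where the $y^b$ are independent affine images of vectors whose entries satisfy A(c). For every matrix $G$ and $k\ge2$,
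$$(\mathbb E\|G\psi\|^k)^{2/k}\le(Ck)^j\,\mathbb E\|G\psi\|^2 .$$

*Proof.* For $j=1$, apply the sub-Gaussian moment bound to each coordinate of $G\psi$, and then Minkowski's inequality in $L^{k/2}$. For larger $j$, apply this bound to $y^j$ conditionally on the other factors. The conditional second moment has the form $\|G'(y^1\otimes\dots\otimes y^{j-1})\|^2$, so induction applies. ∎

**Lemma A.2.** Let $j\le\ell$, and let $V$ be nonrandom with at most $NT$ orthonormal columns. Define $\hat M$ by (3) on one fold, and put
$$\phi_t=V^\top\bigotimes_{b\le j}u_t^b,\qquad M=\frac1T\sum_t\phi_t\phi_t^\top,\qquad \Gamma_t=V^\top\bigotimes_{b\le j}(u_t^bu_t^{b\top}+\tau^2I)\,V .$$
Suppose that
$$\operatorname{tr}\Gamma_t\le\gamma_1,\qquad T^{-1}\sum_t\Gamma_t\preceq M+\gamma_2I,\qquad T\ge\omega^3d\gamma_1(1+d\gamma_2).$$
Let $Q_k$ project on the orthogonal complement of $eig_k(\hat M)$. Then w.h.p., for all $k$,
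$$\|Q_kMQ_k\|\le3/(k+1)+3/d. \tag{5}$$
In the setting of Proposition 2.1, the vector $\phi_*=V^\top\bigotimes_{b\le j}u_*^b$ consequently satisfies
$$\|Q_d\phi_*\|\le3\omega^{-1/2}. \tag{6}$$

*Proof.* Let $\Phi_t$ be the summand in (3), so that $\mathbb E\Phi_t=\phi_t\phi_t^\top$. For $S\subset\{1,\dots,j\}$, obtain $y_S$ from $V^\top\bigotimes_bx_t^b$ by replacing the views in $S$ with independent $N(0,\tau^2I)$ vectors. If $\mathbb E'$ integrates these vectors, then
$$\Phi_t=\sum_S(-1)^{|S|}\,\mathbb E'\,y_Sy_S^\top,\qquad \mathbb E\,y_Sy_S^\top\preceq\Gamma_t .$$
Lemma A.1 gives $(\mathbb E\|\Phi_t\|^L)^{1/L}\le(CL)^j\gamma_1$. Together with Cauchy–Schwarz, it also gives, for every vector $a$,
$$\mathbb E\|\Phi_ta\|^2\le4^j\max_S\big(\mathbb E\|y_S\|^4\,\mathbb E\langle y_S,a\rangle^4\big)^{1/2}\le C^j\gamma_1\,a^\top\Gamma_ta .$$

Put $H=M+I/d$ and $\Psi_t=H^{-1/2}\Phi_tH^{-1/2}$. Since $H^{-1}\preceq dI$,
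$$\Big\|\sum_t\mathbb E\Psi_t^2\Big\|\le C^jTd\gamma_1(1+d\gamma_2),\qquad \big(\mathbb E\max_t\|\Psi_t\|^L\big)^{1/L}\le e\,d\,(CL)^j\gamma_1 .$$
We use the matrix moment inequality of Chen, Gittens and Tropp (2012, Theorem A.1), after symmetrization. For independent self-adjoint matrices of dimension at most $e^L$, it states that
$$\Big(\mathbb E\Big\|\sum_t(\Psi_t-\mathbb E\Psi_t)\Big\|^L\Big)^{1/L}\le C\sqrt L\,\Big\|\sum_t\mathbb E\Psi_t^2\Big\|^{1/2}+CL\big(\mathbb E\max_t\|\Psi_t\|^L\big)^{1/L}.$$
The right side is $o(T)$. By Markov's inequality, w.h.p.
$$\tfrac12H\preceq\hat M+I/d\preceq\tfrac32H .$$
Hence $\|Q_kMQ_k\|\le2\lambda_{k+1}(\hat M+I/d)\le3\lambda_{k+1}(H)$, where $\lambda_{k+1}$ is the $(k+1)$-th largest eigenvalue. Since $\operatorname{tr}M\le1$, (5) follows.

For (6), let $z$ be the unit vector along $Q_d\phi_*$. By (5), some good date has $\langle z,\phi_t\rangle^2\le6/(dw)\le6/\omega$. Every good date also has $\|\phi_t-\phi_*\|\le\ell/\omega$. ∎

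### A.2 Proof of Proposition 2.1

Note that $d\le T$ and $wT\ge\omega^5N\tau^2\ge\omega^5$. All statements below hold w.h.p.

*Case (ii).* Work in view 1 and fold $I_0$. By Lemma A.1, for all $s\ne t$,
$$|\langle x_s,x_t\rangle-\langle u_s,u_t\rangle|\le CL(\tau+\tau^2\sqrt N)=o(1).$$
Also $\langle x_s-u_s,u_*\rangle=o(1)$ and $\|x_s\|^2\le CLN\tau^2$. For a good $t$, the average $\bar x$ in step 4 includes every other good date. Thus
$$\|\bar x\|^2\le1+o(1)+CLN\tau^2/(wT-1)\le2,\qquad \langle\bar x,u_*\rangle\ge c_0^2/2-o(1),$$
which proves the claim.

*Case (i), linear layer.* Apply Lemma A.2 to each view with $V=I$, $\gamma_1=2N\tau^2$ and $\gamma_2=\tau^2$.

Suppose that $\|P_bu_*^b\|\ge c_0/2$ for some $b$. Since $d_0\tau^2\le1$, a good $t\in I_0$ has $\|P_bx_t^b\|\le C\sqrt L$. It also has $\langle P_bx_t^b,u_*^b\rangle\ge c_0^2/4-o(1)$, and we are done.

Otherwise (6) gives $\|W_b^\top u_*^b\|\ge c_0/3$ for all $b$. Then $W_b$ is nonempty, so $d_0=\lfloor\tau^{-2}\rfloor$ and $d>\tau^{-2}$. Now (5), with $k=d_0$, yields
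$$T^{-1}\sum_{t\in I_1}W_b^\top u_t^bu_t^{b\top}W_b\preceq6\tau^2I. \tag{7}$$
Removing the leading directions has thus made every remaining direction weak.

We need (7) on the later folds too, and these may have different signals. We therefore carry out the linear layer on the union of the folds and retain independence as follows. In step 1, and from here on, Algorithm 1 is run on a random reallocation of the dates: pool $I_1,\dots,I_\ell$ and reassign each date independently and uniformly to one of these folds. Each new fold has at least $wT/2$ good dates. This changes the constant 3 in (6) to 4, which is harmless below. In Algorithm 2 the pooled folds have at most $T$ dates. In general, a new fold has at most $2T$, which again affects only constants.

Let $M^{(j)}=T^{-1}\sum_{t\in I_j}u_t^bu_t^{b\top}$ for the new folds. These matrices have a common mean $\bar M$ over the reallocation. Each summand, conjugated by $(\bar M+I/d)^{-1/2}$, is positive semidefinite with norm at most $d/T\le\omega^{-4}$. The matrix Chernoff inequality (Tropp, 2012) therefore gives
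$$\tfrac12(\bar M+I/d)\preceq M^{(j)}+I/d\preceq\tfrac32(\bar M+I/d)\qquad\text{for all }j .$$
Hence (7) holds on every fold $I_j$, $j\ge1$, with $6$ replaced by a constant $C$. We condition on this reallocation.

*Case (i), kernel layers.* At layer $j\ge2$, the matrix $V=V_{j-1}\otimes W_j$ is independent of the noise in $I_j$. Its trace bound factorizes:
$$\operatorname{tr}\Gamma_t\le(1+2^jd\tau^2)\big(1+\min\{d,N\}\tau^2\big)\le2^{j+2}d\min\{d,N\}\tau^4=:\gamma_1 .$$

The range of $V$ lies in that of $\bigotimes_bW_b$, so in $\Gamma_t$ we may replace $u_t^b$ by $W_bW_b^\top u_t^b$. Expand the tensor product and average over $t$.

- The term with no factor $\tau^2I$ gives $M$.
- A term with at least two such factors is at most $\tau^4I$.
- A term with exactly one such factor also contains a signal factor, because $j\ge2$. Keep one signal factor and bound the others by $I$. By (7), the average is at most $C\tau^4I$.

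So $\gamma_2=C2^j\tau^4$ is admissible, and
$$\omega^3d\gamma_1(1+d\gamma_2)\le C^\ell\omega^3(d^2N\tau^4+d^4\tau^8)\le T .$$
Lemma A.2 therefore applies. For $z_j=V_j^\top\bigotimes_{b\le j}u_*^b$, it gives $\|z_j\|\ge(c_0/3)\|z_{j-1}\|-4\omega^{-1/2}$. Thus $\|z_\ell\|\ge(c_0/4)^\ell$.

*Case (i), pre-images.* This step sweeps through the tensor factors, as Bakshi et al. (2025) do for product states. For a good $t\in I_0$, put
$$\beta_0=\operatorname{tr}V_\ell^\top V_\ell\le T,\qquad \beta_j=x_t^{j\top}A_{tj}x_t^j .$$
Then $\operatorname{tr}A_{tj}=\beta_{j-1}$ and $\beta_\ell=\|V_\ell^\top\bigotimes_bx_t^b\|^2$. Jensen's inequality gives
$$\mathbb E\beta_\ell\ge\big((c_0/4)^\ell-\ell/\omega\big)^2\ge2(c_0/5)^{2\ell}.$$
By Lemma A.1 and the Paley–Zygmund inequality, $\beta_\ell\ge(c_0/5)^{2\ell}$ with probability at least $C^{-\ell}$. There are at least $\omega^5$ independent good dates, so this occurs for one of them. For that date, some $j$ has
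$$\beta:=\beta_j/\beta_{j-1}\ge(\beta_\ell/\beta_0)^{1/\ell}\ge c/\omega .$$

Write $\bar A=A_{tj}/\beta_{j-1}$ and $x=x_t^j$. The matrix $\bar A$ has trace one and is independent of $\varepsilon_t^j$. Hence $\|\bar A^{1/2}(x-u_*^j)\|\le C\sqrt L/\omega$, simultaneously for all good $t$ and all $j$. It follows that
$$\|\bar Ax\|\le\sqrt\beta,\qquad \langle\bar Ax,u_*^j\rangle\ge\beta-C\sqrt{\beta L}/\omega\ge\beta/2 .$$
The normalized vector has inner product at least $\sqrt\beta/2\ge1/\omega$ with $u_*^j$. ∎

The random reallocation above is part of Algorithm 1, performed before step 1.

### A.3 Proof of Theorem 2.1

Assume $\epsilon\le1$, since otherwise zero is accurate enough. There are at most $2\omega^4\log N+1\le\omega^5$ stages, each taking polynomial time. We prove by induction that
$$\|\hat\theta_s-\theta_s\|\le R\qquad\text{for all targets } s. \tag{8}$$
This holds initially. Constants below do not depend on $A$, which is chosen last. During every stage, $R^2\ge N\epsilon\ge\omega^A$.

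*Folds.* Every cube contains a dyadic cube with at least $4^{-r}$ of its volume. By A(b) and Chernoff's inequality, w.h.p. every cube with $T|Q|\ge\omega^9$ contains at least $T|Q|/\omega^7$ dates from each fold of each stage and half.

*Interpolation.* Fix nodes $z_1=0,z_2,\dots,z_q\in[0,1)^r$ that are unisolvent for polynomials of degree $\lceil\alpha\rceil-1$. By continuity, nodes chosen in $z_j+[0,c]^r$ remain unisolvent, and their Lagrange polynomials have bounded coefficients.

Let $h=(\sqrt\epsilon/\omega^3)^{1/\alpha}$. Since $T\epsilon^\kappa\ge T\epsilon^{1/\nu}\ge\omega^A$, the fold property applies to all cubes used below. Identify a cube $Q$ of side $h$ with $[0,1]^r$, taking any corner as the origin. Choose targets $s_1,\dots,s_q$ whose factors lie in the small cubes at the nodes. If the chosen corner is $F_s$ for a target $s$, take $s_1=s$.

The Lagrange polynomials $p_j$ are bounded on $Q$ by a constant $C_1\ge1$ and are $C/h$-Lipschitz. Taylor's theorem gives
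$$\Big\|g(f)-\sum_jp_j(f)\theta_{s_j}\Big\|\le C\sqrt N\,h^\alpha\le CR/\omega^3,\qquad f\in Q. \tag{9}$$
By (8), every $g(f)$ is therefore within $CR$ of $\mathcal V$.

*Blocks and pilot estimates.* Condition on the past and suppose (8) holds. The randomness of the current stage is fresh. For any polynomial-size family of vectors $v$ with bounded entries, Bernstein's inequality gives, w.h.p.,
$$\tfrac12\|v\|^2-\omega\le(\ell+1)\|v_{B_b}\|^2\le2\|v\|^2+\omega\qquad\text{for all } b. \tag{10}$$
Apply this to all vectors $\theta_t-v$ with $v\in\mathcal V$, and to all differences of two such vectors.

A union bound over pairs of candidates shows that nearest-point selection satisfies
$$\|(\tilde\theta_t-\theta_t)_{B_0}\|\le\min_{v\in\mathcal V}\|(v-\theta_t)_{B_0}\|+C\sqrt L .$$
With (10), this gives $\|\tilde\theta_t-\theta_t\|\le C_2R$ for a constant $C_2\ge2$. Every retained date then has $\|\theta_t-v_t\|\le3C_2R$. By (10), its signals $u_t^b=\tau(\theta_t-v_t)_{B_b}$ have norm at most one.

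*Good dates.* Fix a target $s$ whose error $D=\theta_s-\hat\theta_s$ has $\|D\|\ge R/2$. By (10), $u_*^b=\tau D_{B_b}$ has norm in $[c_0,1]$.

Take $Q$ with a corner at $F_s$, and the tuple $\mathbf s$ constructed above. Let $Q'\subset Q$ be the cube of side $h/\omega^3$ at that corner. Since $p_j(F_s)=\mathbf 1\{j=1\}$,
$$\theta_t-\sum_jp_j(F_t)\hat\theta_{s_j}-D=\Big[\theta_t-\sum_jp_j(F_t)\theta_{s_j}\Big]+\sum_j\big[p_j(F_t)-p_j(F_s)\big](\theta_{s_j}-\hat\theta_{s_j}).$$
For $F_t\in Q'$, this has norm at most $CR/\omega^3$ by (8) and (9). Rounding the coefficients produces $v^\circ\in\mathcal V_{\mathbf s}$ with $\|\theta_t-v^\circ-D\|\le CR/\omega^3$. In particular, $\|v^\circ-\tilde\theta_t\|\le2C_2R$.

The separated set in step 3 lies in a space of dimension at most $q$, so it has at most $\omega^{3q}$ points. With probability at least $\omega^{-3q}$, independently across dates, $v_t$ is within $R/\omega^2$ of $v^\circ$. In that case $t$ is good, by (10). As $|Q'|=\epsilon^\kappa\omega^{-6\kappa-3r}$, w.h.p. each fold has at least $wT$ good dates if $C_3=6\kappa+3r+3q+8$.

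*Progress.* Condition also on the blocks, the noise in $B_0$, and the guesses. The views then have the form required by Proposition 2.1. We have $d\le\omega^C\epsilon^{-\kappa}$ and $N^{-1}\le\tau^2\le\omega/(N\epsilon)\le\omega^{1-A}$. Therefore
$$dN\tau^2\le\omega^C\epsilon^{-1/\nu},\qquad d^2N\tau^4\le\frac{\omega^C\epsilon^{-2/\nu}}{N},\qquad d^4\tau^8\le\frac{\omega^C\epsilon^{-4/\nu}}{N^4},\qquad N\tau^4\le\frac{\omega^2}{N\epsilon^2}.$$
For $A$ large, (2) now implies the hypotheses of the proposition. Condition (ii) holds if the minimum in (2) equals $N^{-1/2}$, and condition (i) holds otherwise.

Some output thus has $\langle a,D\rangle\ge1/(\tau\omega)\ge R/\omega^2$. Its candidate has squared error at most $(1-\omega^{-4})R^2$, since clipping does not increase the error. If instead $\|D\|<R/2$, the candidate $\hat\theta_s$ already meets this bound.

*Selection.* The observation $X_s$ is reused across stages, so we apply a description-length argument (Dwork et al., 2015). Fix all randomness except $e_s$. The candidates offered to $s$ are then determined by its earlier choices. At most $(NT)^{C\omega^5}$ candidates can ever arise. Hence w.h.p. all pairs $y,y'$ among them satisfy
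$$|\langle e_s,y-y'\rangle|\le C\sqrt{L\omega^5}\,\|y-y'\| .$$
Candidates at one stage differ by at most $2R/\omega^2$. The selected candidate's squared error therefore exceeds the best by at most $C\sqrt{L\omega}\,R\le R^2/(2\omega^4)$.

This proves (8) for the next stage. At termination $R^2<N\epsilon$, which proves the theorem. ∎

### A.4 Proof of Proposition 2.2

All lower bounds use standard normal errors. Most use the following *bump model*. Divide $[0,1]^r$ into $K$ equal cubes. We round $K$ down to an $r$-th power without further mention. Let $\psi\ne0$ be smooth, supported inside the unit cube, bounded by one, and odd under $f_1\mapsto1-f_1$. With $\psi_k$ its rescaling to cube $k$, put
$$g(f)=\sum_k\psi_k(f)\mu_k .$$
Then A(a) holds if all entries of the $\mu_k$ are at most $cK^{-\alpha/r}$ in absolute value.

For independent uniform factors, $\theta_t=a_t\mu_{k_t}$. Here $k_t$ is uniform, and $a_t$ is independent of it, symmetric, and has a fixed positive variance. Chernoff's inequality on dyadic cubes shows that A(b) fails with probability at most $e^{-c\omega}$.

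(a) Take $g_i(f)=f_1$ for all $i$. Each first factor coordinate is then observed with noise variance $1/N$, so the Bayes risk is at least $c/N$.

Next take $K\asymp T^{1-\nu}$ and independent entries $\pm cK^{-\alpha/r}$ for the $\mu_k$. Even with the factors revealed, each sign has squared signal-to-noise ratio of order $(T/K)K^{-2\alpha/r}\asymp1$. The Bayes risk is at least $cK^{-2\alpha/r}\asymp T^{-\nu}$. Since estimators may be clipped, the failure of A(b) is negligible in both cases.

For the upper bound, put the factors on a grid of mesh $N^{-1/\min\{\alpha,1\}}$ and each $g_i$ in a uniform $T^{-\nu/2}$-net of the Hölder ball. The resulting set has log-cardinality $O(TL+NT^{1-\nu})$. Least squares over a finite set has expected squared error at most a constant times the squared approximation error plus the log-cardinality.

(b) By (a), we may assume $T\ge2N$. Let $K\asymp N^{1-\nu}$. Let $\Xi$ hold the first $K$ discrete cosine basis vectors of $\mathbb R^N$, whose entries are at most $\sqrt{2/N}$. Take $\mu_k=\Delta\Xi_{\cdot k}$ with $\Delta^2=cNK^{-2\alpha/r}\asymp K$.

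W.h.p. $H=\Theta\Xi$ has orthogonal columns of squared norm $\asymp T$. The noise matrix $e$ has norm at most $C\sqrt T$. Its projection off the columns of $H$ has smallest singular value at least $c\sqrt T$. So $[H,e]$ also has smallest singular value at least $c\sqrt T$. For every matrix $\hat B$,
$$\|X\hat B-\Theta\|_F^2=\|H\Xi^\top(\hat B-I)+e\hat B\|_F^2\ge cT\big(\|\Xi^\top(\hat B-I)\|_F^2+\|\hat B\|_F^2\big)\ge cTK/2 .$$
Dividing by $NT$ gives $cN^{-\nu}$. ∎

### A.5 Proof of Theorem 2.2(a)

By Proposition 2.2(a), it suffices to prove the bound $\omega^{-C}\epsilon_*$ in two cases.

- **Case I.** $N\le T\le N^2$ and $\epsilon_*=\min\{N^{-1/2},(NT)^{-\nu/2}\}$. Take $K=\epsilon_*\sqrt{NT}$ and $p=N$.
- **Case II.** $T>N^2$, $\alpha\ge r/2$ and $\epsilon_*=(NT^{1/4})^{-\nu}\ge1/N$. Take $K=\epsilon_*NT^{1/4}$ and $p=K$.

In both cases $K\le\min\{\epsilon_*^{-\kappa},\sqrt T,p\}$ and $N^c\le p\le N$.

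Let $o_1,\dots,o_p$ be the columns of a Haar orthogonal matrix $O$ of order $p$. Let $\Xi$ hold $p$ discrete cosine vectors. Use the bump model with
$$\mu_k=\Delta\Xi o_k,\qquad \Delta^2=N\epsilon_*\omega^{-A},$$
where $A$ is a large constant. By concentration on the sphere, all entries of the $\mu_k$ are at most $\Delta\sqrt{2\omega/N}$, except with probability $e^{-c\omega}$. So Assumption A holds outside an event of that probability. With $\zeta=\Delta^4/p$,
$$\zeta\,T/K^2\le C\omega^{-2A}\ \text{ in Case I},\qquad \zeta\,\sqrt T/K\le C\omega^{-2A}\ \text{ in Case II}. \tag{11}$$

We use Theorem 2.2 of Schramm and Wein (2022), summed over the entries of $\Theta$. If $X-\Theta$ is independent standard Gaussian noise and $\hat\Theta$ has degree at most $D$, it states that
$$\mathbb E\|\hat\Theta-\Theta\|_F^2\ge\mathbb E\|\Theta\|_F^2-\sum_{j=1}^{D+1}\frac{\|\operatorname{cum}_j(\Theta)\|_F^2}{(j-1)!}, \tag{12}$$
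where $\operatorname{cum}_j$ is the cumulant tensor of order $j$. Odd cumulants vanish here. The isometry $\Xi$ does not change these norms, so we omit it.

**Claim.** Let $n\le\omega$, and suppose $t_1,\dots,t_{2n}$ contain $j$ distinct dates. Then
$$\|\operatorname{cum}(\theta_{t_1},\dots,\theta_{t_{2n}})\|_F\le(2n)^{Cn}\Delta^{2n}p^{-n/2}K^{1-j}. \tag{13}$$
The cumulant vanishes unless $j-1\le n-1$. In Case II, it vanishes unless $j-1\le(n-1)/2$.

*Proof of the claim.* Apply the law of total cumulance, conditioning on $O$. It expresses the cumulant as a sum over partitions $\mathcal P$ of the $2n$ positions. Each term is the joint cumulant of the conditional cumulants of the blocks.

Given $O$, the dates are independent and symmetric. So each contributing block is even and involves one date, and $j\le|\mathcal P|\le n$. In Case II, the conditional covariance is a nonrandom multiple of $I$. A block of size two then makes the term vanish whenever $|\mathcal P|\ge2$. This proves the vanishing assertions.

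Expand the conditional cumulants into conditional moments. The result is a combination, with absolute coefficients totalling at most $(2n)^{Cn}\Delta^{2n}$, of tensors $\mathbb E_{\mathbf k}\chi$, where
$$\chi=\operatorname{cum}_O\Big(\bigotimes_{l\in P}o_{k_l}:\ P\in\mathcal P\Big).$$
The labels $k_l$ are constant on the blocks of a refinement of $\mathcal P$. Across those blocks they are independent and uniform on $\{1,\dots,K\}$.

For pairings $\pi,\sigma$ of the positions, let $G(\pi,\sigma)=p^{|\pi\vee\sigma|}$. Let $\delta_\pi$ be the tensor that is one when the indices agree along $\pi$ and zero otherwise. It has norm $p^{n/2}$. The Weingarten formula (Collins and Śniady, 2006) reads
$$\mathbb E_O\bigotimes_lo_{k_l}=\sum_{\pi,\sigma}G^{-1}(\pi,\sigma)\,\mathbf 1\{\mathbf k\text{ agrees along }\sigma\}\,\delta_\pi .$$

Give a step from $\sigma$ to $\pi\ne\sigma$ the length $n-|\pi\vee\sigma|$. A step of length $i$ can be made by $i$ exchanges between two pairs, so there are at most $n^{2i}$ such steps from $\sigma$. Hence at most $(2n^2)^\lambda$ paths of total length $\lambda$ start at $\sigma$. Since $p\ge4n^2$, the Neumann series for $G^{-1}$ converges absolutely. It is a sum over paths $\sigma_0,\dots,\sigma_J$ with weights $(-1)^Jp^{-n-\lambda}$.

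Now take a partition $\mathcal Q$ coarser than $\mathcal P$. The product of the moments over its blocks is given by the same formula, with $G$ replaced by its principal submatrix on the pairings that refine $\mathcal Q$. This restricts the sum to paths whose pairings all refine $\mathcal Q$. Möbius inversion therefore shows that $\chi$ is the sum over just those paths for which $\mathcal P\vee\sigma_0\vee\dots\vee\sigma_J$ has one block.

Put $b=|\mathcal P\vee\sigma_0|$. A step of length $i$ makes at most $i$ mergers, so these paths have $\lambda\ge b-1$. Moreover, $|\mathcal P|-b$ pairs of $\sigma_0$ form a forest on the blocks of $\mathcal P$. The labels therefore agree along $\sigma_0$ with probability at most $K^{b-|\mathcal P|}$. Using $K\le p$,
$$\|\mathbb E_{\mathbf k}\chi\|_F\le\sum_{\sigma_0}2p^{-n/2}(2n^2/p)^{b-1}K^{b-|\mathcal P|}\le(2n)^{Cn}p^{-n/2}K^{1-|\mathcal P|}.$$
This proves (13). ∎

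At most $T^jj^{2n}$ date sequences have $j$ distinct values. Since $T\ge K^2$, (11) and the claim bound the sum in (12) by
$$T\zeta\sum_{1\le n\le\omega}(2n)^{Cn}\big(C\omega^{-2A}\big)^{n-1}\le CT\zeta$$
for $A$ large. This is $o(T\Delta^2)$, because $\zeta/\Delta^2=\sqrt{\zeta/p}\to0$. On the other hand, $\mathbb E\|\Theta\|_F^2\asymp T\Delta^2$.

Finally, condition the prior on Assumption A. The entries of $\Theta$ are bounded by $N$. So for $D\le\sqrt\omega$, conditioning changes the right side of (12) by at most $(NT)^{CD}e^{-c\omega}=o(1)$. The risk is at least $c\Delta^2/N=c\omega^{-A}\epsilon_*$. ∎

### A.6 Proof of Theorem 2.2(b)

Let $\epsilon_*=\min\{N^{-1/2},(NT)^{-\nu/2}\}$. In the stated range, $\rho\asymp N^{-1}+T^{-\nu}+\epsilon_*$. By Proposition 2.2(a), we may assume $T\ge N$ and $N\epsilon_*\ge L^6$. Suppose a polynomial-time estimator has risk at most $\epsilon_*/L^4$. We construct a test contradicting the conjecture, using rotations in the manner of Brennan and Bresler (2020).

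Take $K=\epsilon_*\sqrt{NT}\le\sqrt T$, $k_1=\lfloor\sqrt N/L\rfloor$ and $k_2=\lfloor\sqrt T/L\rfloor$. Let $b$ be the largest power of two with $Kk_2b\le T/2$. Put $M=k_2b\asymp T/K$ and $T_1=KM$.

*The reduction.* There is a polynomial-time randomized map sending a fair bit to $N(0,1)$ and the value one to $N(\gamma,1)$, with $\gamma=c/\sqrt L$ and total variation errors at most $(NT)^{-2}$ (Ma and Wu, 2015; Brennan, Bresler and Huleihel, 2018). Apply it to every entry.

Split each column group into sets of $b$ columns and multiply each set by a normalized Hadamard matrix. Multiply on the left by a Haar orthogonal matrix. From the result $Z$, form $Z^\pm=(Z\pm Z')/\sqrt2$, where $Z'$ is independent Gaussian noise. These two matrices have independent noise.

Under the alternative, exactly $M$ columns of each have mean $\pm\mu_1$ and the rest have mean zero. The vector $\mu_1$ is uniform on the sphere of squared radius
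$$\Delta^2=\gamma^2k_1/(2b)\asymp N\epsilon_*/L^3\ge L^3 .$$

Replace column $t$ of $Z^+$ by $a_tZ_t^++\sqrt{1-a_t^2}\,\xi_t$. Here the $\xi_t$ are standard Gaussian and the $a_t$ are independent copies of $\psi$ at a uniform point. Append $M$ simulated observations from each of $K-2$ further bumps, with independent $\mu_k$ uniform on the same sphere. Add pure noise observations to reach $T$ dates, and permute the dates uniformly.

Under the alternative, this panel is a bump model with $\mu_K=0$. Each of the first $K-1$ cubes holds $M$ uniform factor values, and the last cube holds the rest. W.h.p. the entries of the $\mu_k$ are at most $C\Delta\sqrt{L/N}\le cK^{-\alpha/r}$, and A(b) holds.

*The test.* Run the estimator. Reject if some date originating from $Z^+$ has $\hat\theta_t\ne0$ and
$$|\langle\hat\theta_t,Z_t^-\rangle|\ge L\|\hat\theta_t\| .$$
Under the null, $Z^-$ is pure noise independent of the estimates, so the rejection probability tends to zero.

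Under the alternative, the total squared error is at most $T\Delta^2L^{-1/2}$ with probability $1-o(1)$. The first $K-1$ bumps are exchangeable, so bump 1 has expected share at most $1/(K-1)$ of that error. Its error is therefore $o(M\Delta^2)$ with probability $1-o(1)$.

A constant fraction of its dates have $|a_t|\ge c$. One of these satisfies $\|\hat\theta_t-\theta_t\|\le\|\theta_t\|/2$, and hence $|\langle\hat\theta_t,\mu_1\rangle|\ge\Delta\|\hat\theta_t\|/2$. Since $\Delta\gg L$, the test rejects with probability $1-o(1)$. ∎

### A.7 Proof of Theorem 3.1

*Upper bound.* Run Algorithm 2 on the first $T$ dates and put $R=\sqrt{N\epsilon}$. With probability $1-O(1/N)$, all errors are at most $R$ and the interpolation nodes of Appendix A.3 exist. The complementary event contributes $O(1/N)$.

An *expert* is a table of pairs
$$\Big(\sum_jp_j(z)\hat\theta_{s_j},\ \sum_jp_j(z)y_j\Big),\qquad z\in N^{-1}\mathbb Z^r\cap[0,1]^r .$$
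It is indexed by a $q$-tuple of dates, numbers $y_j$, and polynomials $p_j$ of degree at most $\lceil\alpha\rceil-1$. The numbers and the coefficients range over bounded subsets of $N^{-1}\mathbb Z$. There are at most $(NT)^C$ experts.

Cover $[0,1]^r$ by $K_0\le\omega^C\epsilon^{-\kappa}\le\omega^CT\epsilon$ cubes of side $h$. Apply (9) to both $g$ and $m$. Each cube $Q$ then has a *true* expert with two properties. Every pair in its table is within $(CR,C\sqrt\epsilon)$ of $(g(f),m(f))$ for some $f\in Q$. Conversely, every $f\in Q$ has such a pair.

At date $t>T$, let $\tilde\theta_t$ be the vector nearest to $X_t$ among all tables. W.h.p. it is within $CR$ of $\theta_t$. Fix large constants $C'$ and then $C''$. An expert $\mathsf e$ whose table has a pair $(v,y)$ with $\|v-\tilde\theta_t\|\le C'R$ announces, for one such pair, the interval
$$J_{\mathsf e}=\{y'\in[-1,1]:|y'-\bar y|\le C''\sqrt\epsilon\},$$
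where $\bar y$ is $y$ clipped to $[-1,1]$. Every other expert announces $[-1,1]$. By (4), w.h.p. all true experts' intervals contain $m(F_t)$, and at least one has length $O(\sqrt\epsilon)$.

We combine the experts by defensive forecasting (Vovk, Takemura and Shafer, 2005). Let $b_{\mathsf e}(y)$ be the projection of $y$ on $J_{\mathsf e}$, minus $y$. Start with weights $w_{\mathsf e}=1$. The piecewise linear function $\sum_{\mathsf e}w_{\mathsf e}b_{\mathsf e}$ is nonnegative at $-1$ and nonpositive at $1$. Choose $\hat Y_{t+1}$ to be a zero of it, write $b_{\mathsf et}=b_{\mathsf e}(\hat Y_{t+1})$, and update
$$w_{\mathsf e}\leftarrow w_{\mathsf e}\big(1+b_{\mathsf et}(Y_{t+1}-\hat Y_{t+1})/8\big).$$
The total weight is conserved. Since $\log(1+x)\ge x-x^2$ for $|x|\le1/2$, every expert satisfies
$$\sum_t\big[b_{\mathsf et}(Y_{t+1}-\hat Y_{t+1})/8-b_{\mathsf et}^2/16\big]\le CL .$$

When $m(F_t)\in J_{\mathsf e}$, we have $b_{\mathsf et}(m(F_t)-\hat Y_{t+1})\ge b_{\mathsf et}^2$. The true experts are determined by time $T$. Taking expectations therefore gives $\mathbb E\sum_tb_{\mathsf et}^2\le CL$ for each of them. At each date, w.h.p. one of them has
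$$(\hat Y_{t+1}-m(F_t))^2\le2b_{\mathsf et}^2+C\epsilon .$$
The excess risk is at most $CLK_0/T+C\epsilon\le\omega^C\rho$.

*Lower bound.* Three priors entered the proof of Theorem 2.2(b): the two in A.4(a) and the one in A.6. Use them with $2T$ dates. W.h.p., for every $i$, they satisfy
$$|g_i(f)-g_i(f')|\le LN^{-1/2}\|g_{-i}(f)-g_{-i}(f')\|, \tag{14}$$
where $g_{-i}$ omits series $i$. This is immediate for $g_i(f)=f_1$. In the bump models, the nonzero $\mu_k$ have a common norm $\Delta$, entries at most $C\Delta\sqrt{L/N}$, and pairwise inner products $o(\Delta^2)$, which implies (14).

For each $i$, replace series $i$ by fresh noise and forecast $Y_{t+1}=\operatorname{sign}(X_{it})/L$. Then $m=(2\Phi(g_i)-1)/L$, where $\Phi$ is the normal distribution function. Assumption B holds by (14).

On $[-1,1]$, the map $2\Phi-1$ has a Lipschitz inverse. A forecast with excess risk $\eta$ therefore yields an estimator of the last $T$ rows of $\Theta$ with mean squared error at most $CL^2\eta+(NT)^{-1}$.

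The dates are exchangeable under all three priors, so the two Bayes bounds hold for these rows. The test in A.6 works on them too, since w.h.p. they contain at least $M/3$ dates of bump 1. The conclusion follows. ∎
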